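# Connectivity of random graphs with arbitrary independent edges

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a random graph whose edges are independent, with arbitrary probabilities, and let $Z$ be the expected number of cuts containing no edge of $G$. We prove that the union bound over cuts is always tight. The probability that $G$ is disconnected is within an absolute constant factor of $\min(1,Z)$, and it equals $Z-O(Z^{3/2})$. In particular, $G$ is connected with high probability if and only if $Z\to0$. We determine the location and width of the connectivity transition on every weighted graph. We also extend the Erdős–Rényi limit law: if any two given vertices are connected with high probability, then $\mathbb P(G\text{ is connected})=1/(1+Z)+o(1)$.

## 1. Introduction

A *network* is a set $V$ of $n$ vertices with a weight $w_{uv}\in[0,\infty)$ on each pair. The random graph $G$ contains each edge $uv$ independently with probability $1-e^{-w_{uv}}$. This covers every random graph with independent edges, since parallel edges can be combined and edges of probability one can be contracted.

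For disjoint sets $S,S'$, let $w(S,S')$ be the total weight between them, and put $w(\partial S)=w(S,V\setminus S)$. Call $S$ *closed* if no edge of $G$ leaves it. This has probability $f(S)=e^{-w(\partial S)}$. Fix a root $o\in V$. The expected number of empty cuts is
$$Z=\sum_{\emptyset\ne S\subseteq V\setminus\{o\}}f(S).$$
Let $K$ be the number of components of $G$, and put $D=K-1$ and $\mu=\mathbb ED$. Closed sets are unions of components, so
$$1+Z=\mathbb E\,2^D,\qquad \mathbb P(G\text{ is disconnected})\le\mu\le Z.\tag{1}$$
The quantity $1+Z$ is a ferromagnetic Ising partition function, so it can be approximated in randomized polynomial time [10]. Throughout, $c$ and $C$ denote positive absolute constants that may change from line to line.

### Previous results

Erdős and Rényi [6] showed that $G(n,p)$ with $p=(\log n+x)/n$ is connected with probability tending to $e^{-e^{-x}}$. Devroye and Fraiman [4] found the connectivity threshold for graphs sampled from a fixed kernel, under irreducibility, continuity and integrability assumptions. Later work treats soft random geometric graphs [15], graphons [7, 9], and regular graphs with expansion properties [5]. These results use structural hypotheses to show that isolated vertices are the only obstruction. In a general network the obstruction can be a set of any size.

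For general networks, the following is known.

* A minimum cut of weight at least $C\log n$ suffices for connectivity (Lomonosov and Polesskii [13], Alon [1], Karger [11]). This locates the threshold up to a factor of order $\log n$.
* Margulis [14] proved that the transition is sharp on graphs of large edge connectivity, without locating it.
* Hartarsky, Severo and Teixeira [8] bound the probability that two vertices are separated, under an isoperimetric hypothesis. Their bound gives the sharp connectivity threshold for many regular graphs.
* The closest result to ours is Karger's phase transition theorem [12], as stated in [3, Lemma 2.1]. It gives $\mathbb P(G\text{ is disconnected})=(1-O(1/\log n))Z$ once this probability is at most $n^{-C/\log\log n}$. It does not reach the critical window, and it does not decide whether $G$ is connected with high probability.

### New results

**Theorem 1 (connectivity criterion).** *For every network,*
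$$Z-CZ^{3/2}\le \mathbb P(G\text{ is disconnected})\le Z
\qquad\text{and}\qquad
\mathbb P(G\text{ is connected})\le(1+Z)^{-c}.$$
*Consequently,*
$$c\min(1,Z)\le \mathbb P(G\text{ is disconnected})\le\min(1,Z).\tag{2}$$
*Along any sequence of networks, $G$ is connected with high probability if and only if $Z\to0$.*

If every $f(S)\le1-\delta$, Harris's inequality gives $\mathbb P(G\text{ is connected})\ge e^{-Z/\delta}$. Under this condition, with $\delta$ fixed, $G$ is therefore disconnected with high probability if and only if $Z\to\infty$.

The constants are absolute, so (2) can be applied conditionally on random weights. Hence the model of [4], with arbitrary kernels that may depend on $n$, is connected with high probability if and only if $Z\to0$ in probability.

Let $q_{uv}$ be the probability that $u$ and $v$ lie in different components of $G$.

**Theorem 2 (limit law).** *Along any sequence of networks with $\max_{u,v}q_{uv}\to0$,*
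$$\mathbb P(G\text{ is connected})=\frac1{1+Z}+o(1).$$
*If moreover $Z$ is bounded, then the total variation distance between $K-1$ and a Poisson variable of mean $\log(1+Z)$ tends to zero.*

Now let each edge $uv$ arrive at an independent exponential time of rate $w_{uv}$. Let $G_t$ be the graph at time $t$, and let $T$ be the time at which it becomes connected. Suppose that $n\ge3$ and that the minimum cut weight $\lambda$ is positive. Define $t_*$ and $\sigma$ by the following sums over cuts:
$$\sum_S e^{-t_*w(\partial S)}=1,\qquad \sigma^2=\sum_S\frac{e^{-t_*w(\partial S)}}{w(\partial S)^2}.$$

**Theorem 3 (location and width of the transition).** *For every such network,*
$$c\sigma^2\le\operatorname{Var}T\le\mathbb E(T-t_*)^2\le C\sigma^2.$$
*Along a sequence of networks, there are deterministic numbers $a$ with $T/a\to1$ in probability if and only if $\lambda t_*\to\infty$. In that case $T/t_*\to1$ in probability.*

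These results rest on concentration bounds for $K$ that do not involve $n$.

**Theorem 4 (number of components).** *For every network:*

*(a) $\mathbb E e^{\theta(D-\mu)}\le e^{C\theta^2\mu}$ for $|\theta|\le c$. In particular, $\operatorname{Var}K\le C\mu$.*

*(b) For every integer $k\ge\max(2,\mu+1)$,*
$$\mathbb P(K\ge k)\le\Big(\frac{C\mu}{k}\log^4\frac{ek}{\mu+1}\Big)^{k/2}.$$

*(c) $\mathbb E\,4^D\le e^{C\mu}$.*

They also show exactly when the classical Erdős–Rényi picture holds.

**Corollary 5.** *Suppose that $\max_v f(\{v\})\to0$ and $\sum_v f(\{v\})\to a<\infty$. The following are equivalent.*

*(i) $Z\to e^a-1$.*

*(ii) The number of isolated vertices converges in law to $\mathrm{Poisson}(a)$, and with high probability all other vertices form one component.*

### Sharpness

For a triangle whose edges are each missing with probability $x$, we have $Z=3x^2$, and the disconnection probability is $3x^2-2x^3$. So the exponent $3/2$ in Theorem 1 is optimal.

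For an $n$-cycle whose edges are each missing with probability $a/n$, we have $1+Z\to\cosh a$ and $\mathbb P(G\text{ is connected})\to(1+a)e^{-a}$. So the hypothesis of Theorem 2 cannot be dropped.

The analogue of Theorem 1 fails already for 2-edge-connectivity. Arrange $m=\lfloor 2^bb^{-1/3}\rfloor$ cliques of size $b$ in a ring. Join consecutive cliques by a perfect matching, and keep each matching edge with probability $1/2$. As $b\to\infty$, with high probability every matching keeps an edge, and then the graph is 2-edge-connected. Yet the expected number of cuts with at most one edge is at least $m(m-1)b4^{-b}\to\infty$.

### Method

Adding the edge $uv$ lowers $\mu$ by $q_{uv}$. The main step, Lemma 8, shows that every network has an edge for which $q_{uv}$ is at most $\mu/n$ times a logarithmic factor. Imagine always revealing an infinitesimal amount of such an edge, and contracting it if it appears. The conditional expectation of $K$ is then a martingale whose jumps stay small until few vertices remain. Section 3 turns this idea into a maximum principle. Adaptive contraction with exponential clocks is also used in [8], with a different selection rule and purpose.

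The only outside results we use are Harris's inequality and, in Section 6, a standard Stein–Chen bound.

## 2. Every network has an edge of small influence

In this section $n\ge2$, so $0<\mu\le n-1$. For a partition $\Pi$ of $V$, let $w(\Pi)$ be the total weight of the pairs joining different parts.

Let $\Pi_t$ be the partition into components of $G_t$. Put
$$K_t=|\Pi_t|,\qquad D_t=K_t-1,\qquad \mu(t)=\mathbb ED_t,\qquad r(t)=\mathbb E\,w(\Pi_t).$$
Thus $\mu=\mu(1)$. The process $K_t$ decreases by one at rate $w(\Pi_t)$, so $\mu'(t)=-r(t)$. The function $r$ is nonincreasing.

**Lemma 6.** *If $\Pi$ has $j\ge2$ parts, then $\mu\ge(j-1)e^{-2w(\Pi)/j}$.*

*Proof.* The boundary weights of the parts sum to $2w(\Pi)$. Discard a part of largest boundary weight. The other $j-1$ parts have average boundary weight at most $2w(\Pi)/j$. The number of them that are closed is at most $D$. Take expectations and use convexity of the exponential. ∎

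The next lemma is a form of the contraction estimate of [11, 13].

**Lemma 7.** *For integers $k\ge2$ and all $t\ge0$,*
$$\mathbb E\binom{K_t}{k}\le\binom nk\Big(\frac{\mu}{k-1}\Big)^{kt/2}.$$

*Proof.* Put $\rho=\frac12\log\frac{k-1}{\mu}$. By Lemma 6, every partition with $j\ge k$ parts has weight at least $j\rho$. Hence
$$\frac{d}{dt}\mathbb E\binom{K_t}k=-\mathbb E\Big[w(\Pi_t)\binom{K_t-1}{k-1}\Big]\le-k\rho\,\mathbb E\binom{K_t}k .$$
Integrate, starting from $K_0=n$. ∎

Set $B=36$. Call a pair $uv$ *quiet* if
$$q_{uv}\le B\,\frac{\mu}{n}\log\frac{en}{\mu+1}.$$

**Lemma 8.** *If $w$ is not identically zero, then some pair of positive weight is quiet. Moreover, if $\ell:=\log\frac{n-1}{\mu}\ge1$, then $r(1)\le2\mu\ell^2$.*

*Proof.* Put $L=\log\frac{en}{\mu+1}\ge1$. If $\ell<1$, then $\mu/n\ge1/(2e)$ and every pair is quiet. So assume $\ell\ge1$.

Fix $t<1$ and condition on $G_t$. Contract its components. The edges arriving during $(t,1]$ form the random graph of a network with $K_t$ vertices and total weight $(1-t)w(\Pi_t)$. Apply Lemma 6 to the partition of this network into singletons. When $D_t\ge1$, it gives
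$$\mathbb E[D_1\mid G_t]\ge D_t\exp\big(-2(1-t)w(\Pi_t)/D_t\big).$$
Jensen's inequality for the probability measure with density $D_t/\mu(t)$ now yields
$$\mu\ge\mu(t)\exp\big(-2(1-t)r(t)/\mu(t)\big).\tag{3}$$

Define $y(s)=\log(\mu(1-s)/\mu)$ for $0\le s\le1$. This function increases from $0$ to $\ell$, and (3) says that $y(s)\le2sy'(s)$. Therefore
$$y(s)^2/s\ \text{ is nondecreasing on }(0,1].\tag{4}$$

Choose $s_0\in(0,1]$ with $y(s_0)=1$. Since $r$ is nonincreasing,
$$s_0\,r(1)\le\mu(1-s_0)-\mu=(e-1)\mu\le2\mu.$$
If $s\ge s_0$, then $1/s_0\le y(s)^2/s$ by (4). If $s<s_0$, then $1/s_0\le1/s$. So for every $s\in(0,1]$,
$$r(1)\le2\mu\max(1,y(s)^2)/s.\tag{5}$$
Taking $s=1$ proves the second assertion.

We have $r(1)=\sum w_{uv}q_{uv}$, while Lemma 6 gives $\sum w_{uv}\ge n\ell/2$. By (5), for every $s\in(0,1]$,
$$\min_{w_{uv}>0}q_{uv}\le\frac{4\mu}{n}\cdot\frac{\max(1,y(s)^2)}{s\ell}.\tag{6}$$
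If $\ell\le L$, take $s=1$, and we are done.

Suppose that $\ell>L$. Then $\mu<1$, and hence $L\ge\log n$. Lemma 7 with $k=2$ gives $\mu(t)\le n^2\mu^t$. For $s=L/\ell$, it follows that
$$y(s)\le2\log n+s\log(1/\mu)\le3L.$$
The right side of (6) is then at most $36\mu L/n$. ∎

## 3. A maximum principle

Let $w/uv$ be the network obtained by identifying $u$ and $v$ and adding parallel weights. Its root is the image of $o$. Write $\partial_{uv}=\partial/\partial w_{uv}$.

For any function $F$ of the graph, conditioning on the state of $uv$ gives
$$\partial_{uv}\mathbb EF(G)=\mathbb EF(G+uv)-\mathbb EF(G).\tag{7}$$
In particular, if $U(w)=\mathbb Eg(K)$ for some function $g$, then $\partial_{uv}U(w)=U(w/uv)-U(w)$. Also,
$$\mu(w/uv)=\mu-q_{uv},\qquad\partial_{uv}\mu=-q_{uv}.$$

**Lemma 9.** *Let $U(w)=\mathbb Eg(K)$ and $n_0\ge1$. Let $\Psi$ be a function on rooted networks with at least $n_0$ vertices, continuously differentiable in the weights. Suppose that*

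1. *$U\le\Psi$ when $n=n_0$;*
2. *$U\le\Psi$ when $n>n_0$ and $w\equiv0$;*
3. *$\Psi(w/uv)\le\Psi(w)+\partial_{uv}\Psi(w)$ when $n>n_0$ and $uv$ is quiet.*

*Then $U\le\Psi$ for all networks with $n\ge n_0$.*

*Proof.* Use induction on $n$. Suppose that $U(w')>\Psi(w')$ for a network $w'$ with $n>n_0$ vertices. Let $w$ maximize $U-\Psi$ on the compact box $0\le w\le w'$. The maximum is positive, so $w\not\equiv0$ by condition 2. Lemma 8 provides a quiet pair with $w_{uv}>0$. By induction and condition 3,
$$\partial_{uv}(U-\Psi)(w)\le\Psi(w/uv)-U(w)-\partial_{uv}\Psi(w)\le\Psi(w)-U(w)<0.$$
Decreasing $w_{uv}$ slightly therefore increases $U-\Psi$, a contradiction. ∎

We will use the elementary inequality
$$e^{-x-x^2}\le1-x\qquad(x\le1/2).\tag{8}$$

## 4. Proofs of Theorems 4 and 1

All statements are trivial for $n=1$.

**Proof of Theorem 4(a).** Let $|\theta|\le1/(128B^2)$ and put $b=128B^2\theta^2\le|\theta|$. Define
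$$\Phi(N,m)=\theta m+b\big(m-m^{3/2}N^{-1/2}\big),\qquad\Phi(0,0)=0.$$
The function $N(m/N)^{3/2}$ is convex, so $\Phi$ is concave and continuous on the cone $0\le m\le N$.

Apply Lemma 9 with $n_0=1$, $U=\mathbb Ee^{\theta D}$ and $\Psi=\exp\Phi(n-1,\mu)$. Conditions 1 and 2 hold with equality.

For condition 3, put $x=\mu/(n-1)\in(0,1]$ and $q=q_{uv}$. Since $\mu/n\le x\le(\mu+1)/n$, a quiet pair satisfies
$$q\le Bx\log(e/x)\le4Bx^{3/4}.$$
At the point $(n-1,\mu)$ we have
$$\partial_N\Phi=\tfrac b2x^{3/2},\qquad \alpha:=\partial_m\Phi=\theta+b\big(1-\tfrac32\sqrt x\big),\qquad|\alpha|\le2|\theta|.$$
Thus $|\alpha q|\le1/2$ and $(\alpha q)^2\le64B^2\theta^2x^{3/2}=\partial_N\Phi$. By concavity and (8),
$$\frac{\Psi(w/uv)}{\Psi(w)}\le e^{-\partial_N\Phi-\alpha q}\le1-\alpha q=1+\frac{\partial_{uv}\Psi(w)}{\Psi(w)}.$$
Lemma 9 gives $\mathbb Ee^{\theta D}\le e^{\theta\mu+b\mu}$. The variance bound follows by expanding at $\theta=0$. ∎

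**Proof of Theorem 4(b).** Fix $k\ge2$ and $a\in(0,k-1]$. Put
$$L=\log\frac{ek}{a+1}\ge1,\qquad R=(4B)^2,\qquad n_0=\lceil RkL^2\rceil.$$
For $n>n_0$, put $z_n=n/(kL^2)\ge R$ and $\zeta_n=2Bz_n^{-3/4}/L\le1/2$. Define
$$\Psi(w)=A_n\Big(\frac{\mu+a}{k-1}\Big)^{k/2},\qquad A_{n_0}=\binom{n_0}k,\qquad A_n=A_{n-1}e^{\zeta_n^2}.$$
We apply Lemma 9 to $U=\mathbb P(K\ge k)$. Condition 1 follows from Lemma 7. Condition 2 holds because $\Psi\ge1$ when $\mu=n-1$.

For condition 3, let $uv$ be quiet and put $\eta=q_{uv}/(\mu+a)$. The function $x\mapsto x\log\frac{en}{x+1}$ is increasing on $[0,n-1]$. Considering the cases $\mu\le a$ and $\mu\ge a$ separately, we get
$$\eta\le\frac Bn\log\frac{en}{a+1}=\frac Bn\,(L+2\log L+\log z_n)\le\frac{4BLz_n^{1/4}}n.$$
Hence $k\eta/2\le\zeta_n$. By (8),
$$\frac{\Psi(w/uv)}{\Psi(w)}=e^{-\zeta_n^2}(1-\eta)^{k/2}\le1-\frac{k\eta}2=1+\frac{\partial_{uv}\Psi(w)}{\Psi(w)}.$$
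So $U\le\Psi$ whenever $n\ge n_0$.

Finally,
$$\sum_{n>n_0}\zeta_n^2\le4B^2k\int_R^\infty z^{-3/2}\,dz=2Bk.$$
Thus $A_n\le(en_0/k)^ke^{2Bk}\le(CL^2)^k$, and
$$\mathbb P(K\ge k)\le(CL^2)^k\Big(\frac{\mu+a}{k-1}\Big)^{k/2}.$$
For $n<n_0$, the same bound follows directly from Lemma 7. It therefore holds for all networks and all $a\in(0,k-1]$. For a given network, take $a=\mu$. ∎

**Proof of Theorem 4(c).** Suppose that $\mu\le1$. By (b),
$$\mathbb E[4^D;D\ge2]\le\mu^{3/2}\sum_{k\ge3}4^k\Big(\frac{C\log^4(ek)}k\Big)^{k/2}\le C\mu^{3/2}.\tag{9}$$
So $\mathbb E4^D\le1+4\mu+C\mu^{3/2}\le e^{C\mu}$.

Suppose that $\mu\ge1$. By (b), there is an absolute constant $C_1$ such that $\mathbb P(K\ge k)\le8^{-k}$ for $k\ge C_1\mu$. So $\mathbb E4^D\le4^{C_1\mu}+1\le e^{C\mu}$. ∎

**Proof of Theorem 1.** If $Z\le1$, then (1) and (9) give
$$0\le Z-\mathbb P(D\ge1)=\mathbb E[2^D-2;D\ge2]\le CZ^{3/2}.$$
If $Z>1$, the first assertion is trivial.

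Taking $\theta$ to be a small negative constant in Theorem 4(a) gives $\mathbb P(D=0)\le e^{-c\mu}$. Theorem 4(c) gives $1+Z\le e^{C\mu}$. Together these prove the second assertion. Then (2) follows from $1-(1+Z)^{-c}\ge(1-2^{-c})\min(1,Z)$. ∎

## 5. Proofs of Theorem 3 and Corollary 5

**Proof of Theorem 3.** Let $Z(t)=\sum_Se^{-tw(\partial S)}$. Choose a random cut $S$ with probability $e^{-t_*w(\partial S)}$, and let $W$ be its weight. Then
$$Z(t_*+s)=\mathbb Ee^{-sW},\qquad\sigma^2=\mathbb EW^{-2},\qquad\mathbb EW\ge1/\sigma.$$

For $s\ge0$, inequality (2) gives
$$c\,\mathbb Ee^{-sW}\le\mathbb P(T>t_*+s)\le\mathbb Ee^{-sW}.\tag{10}$$
Integrating against $2s\,ds$ yields $2c\sigma^2\le\mathbb E(T-t_*)_+^2\le2\sigma^2$.

For $0\le s\le t_*$, Theorem 1 and Jensen's inequality give
$$\mathbb P(T\le t_*-s)\le Z(t_*-s)^{-c}\le e^{-cs/\sigma}.$$
Hence $c\sigma^2\le\mathbb E(T-t_*)^2\le C\sigma^2$.

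Put $b=\mathbb ET-t_*$. To obtain the lower bound on the variance, it suffices to show that $\operatorname{Var}T\ge cb^2$. We apply (10) in three cases.

* If $b\le0$, use $\mathbb P(T>t_*)\ge c$.
* If $b>0$ and $Z(t_*+b/2)\le1/2$, use $\mathbb P(T\le t_*+b/2)\ge1/2$.
* Otherwise, $Z(t_*+2b)\ge Z(t_*+b/2)^4\ge1/16$ by Jensen's inequality. So $\mathbb P(T>t_*+2b)\ge c$.

In each case $|T-\mathbb ET|\ge|b|/2$ with probability at least $c$, as required.

Since $\sigma\le1/\lambda$, the condition $\lambda t_*\to\infty$ implies $T/t_*\to1$. Conversely, suppose that $T/a\to1$. Since $\mathbb P(T>2a)\ge e^{-2\lambda a}$, we have $\lambda a\to\infty$. Therefore $(T-t_*)/a\to0$ in probability. It follows that $t_*/a\to1$ and $\lambda t_*\to\infty$. ∎

**Proof of Corollary 5.** Let $I\le D$ be the number of isolated vertices other than $o$. With high probability $o$ is not isolated. So (ii) says that $I$ converges in law to $\mathrm{Poisson}(a)$ and that $\mathbb P(D=I)\to1$.

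Assume (ii). Then $\mathbb P(D=0)\to e^{-a}>0$, so $Z$ and $\mu$ are bounded by Theorem 1. By Theorem 4(c), $2^D$ is uniformly integrable. Hence $1+Z\to e^a$.

Assume (i). Harris's inequality gives $\liminf\mathbb E\binom Ij\ge a^j/j!$ for each $j$. On the other hand,
$$\sum_j\mathbb E\binom Ij=\mathbb E2^I\le\mathbb E2^D\to e^a.$$
So $\mathbb E\binom Ij\to a^j/j!$ for every $j$, which gives the Poisson limit. Also $\mathbb P(D\ne I)\le\mathbb E2^D-\mathbb E2^I\to0$. ∎

## 6. The limit law

Put $h_v=q_{ov}$ and $h=\max_vh_v$. Our goal is to show that $\mathbb ED(D-1)\le\mu^2+o(1)$ when $h\to0$ and $\mu$ is bounded. We first prove this when $h$ is polynomially small. Lemma 9 then removes the rate assumption.

**Proposition 10.** *Fix $M$. Along any sequence of networks with $n\to\infty$, $\mu\le M$ and $h\le2n^{-1/10}$,*
$$\mathbb ED(D-1)\le\mu^2+o(1).$$

*Proof.* By Theorem 4(c), $\mathbb E4^D$ and $Z$ are bounded. By Lemma 8, $r:=r(1)=O(\log^2n)$. All sets summed over below are nonempty subsets of $V\setminus\{o\}$.

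*Step 1: independent closed sets rarely interact.* Say that $S$ and $S'$ *$\beta$-interact* if they intersect, or if they are disjoint and $w(S,S')\ge\beta$. We claim that for each fixed $\beta>0$,
$$\sum_{S,S'\ \beta\text{-interacting}}f(S)f(S')\to0.\tag{11}$$

Let $X$ be the set of vertices outside the component of $o$. Let $(X',D')$ be an independent copy of $(X,D)$. We have $\mathbb E\,w(\partial X)\le r$, and therefore
$$\mathbb E\,w(X,X'\setminus X)\le hr\to0.$$

Next take $j=\lfloor n^{1/20}\rfloor$ independent copies $X_1,\dots,X_j$ of $X$. The probability that some vertex lies in more than $20$ of them is at most $n(jh)^{21}=o(1)$.

Divide $\bigcup_iX_i$ into nonempty cells, according to which of the $X_i$ contain a vertex. A cell $S$ avoids $o$, so $f(S)\le h$, and hence $w(\partial S)\ge1$ for large $n$. The boundary weights of the cells sum to at most $2\sum_iw(\partial X_i)$. So the expected number of cells is at most $2jr$.

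If no vertex lies in more than $20$ sets, each cell accounts for at most $\binom{20}2=190$ intersecting pairs $X_i,X_{i'}$. Thus
$$\mathbb P(X\cap X'\ne\emptyset)\le o(1)+380jr\Big/\binom j2\to0.$$

We have shown that $X$ and $X'$ $\beta$-interact with probability $o(1)$. Every closed set avoiding $o$ lies in $X$. So the sum in (11) is at most
$$\mathbb E\big[2^{D+D'};\ X\text{ and }X'\ \beta\text{-interact}\big].$$
This tends to zero by Cauchy–Schwarz.

*Step 2: components do not appear in groups of three or more.* Fix $\beta>0$. Let $\mathcal A_\beta$ be the family of sets $A$ such that

* every partition of $A$ into two nonempty parts has weight at least $\beta$ between the parts;
* the induced graph $G[A]$ has at least three components with probability at least $\beta$.

We claim that
$$\sum_{A\in\mathcal A_\beta}f(A)\to0.\tag{12}$$
Otherwise, pass to a subsequence along which the sum tends to some $\tau>0$.

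Fix an integer $j\ge2$. Call $(A_1,\dots,A_j)\in\mathcal A_\beta^j$ *good* if no two entries $(\beta/j)$-interact. By (11), the sum of $\prod_if(A_i)$ over good tuples tends to $\tau^j$.

The union of a good tuple determines it up to order. Indeed, let $(A_i)$ and $(A_i')$ be good tuples with the same union. The weight between $A'_l$ and the rest of the union is less than $\beta$, so $A_l'$ cannot split any $A_i$. The same holds with the roles exchanged, so the two partitions agree.

For a good tuple, consider the event that every $A_i$ is closed and every $G[A_i]$ has at least three components. It has probability at least $\beta^j\prod_if(A_i)$. On this event, the union is closed and $D\ge3j$. There are at most $2^D$ closed sets avoiding $o$. Consequently,
$$\frac{(\beta\tau)^j}{j!}\le\limsup\mathbb E[2^D;D\ge3j].$$
For large $j$, Theorem 4(b) bounds the right side by
$$\sum_{k>3j}2^k\Big(\frac{CM\log^4(ek)}k\Big)^{k/2}\le\sum_{k>3j}k^{-2k/5}\le j^{-6j/5}.$$
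Since $j!\le j^j$, we get $\beta\tau\le j^{-1/5}$ for all large $j$. This contradiction proves (12).

*Step 3: the second factorial moment.* Let $\pi(S)\le f(S)$ be the probability that $S$ is a component. Then $\sum_S\pi(S)=\mu$, and
$$\mathbb ED(D-1)=\sum_{S\cap S'=\emptyset}\pi(S)\pi(S')e^{w(S,S')}.$$
Fix $\varepsilon\in(0,1/3)$. Pairs with $w(S,S')<\varepsilon$ contribute at most $e^\varepsilon\mu^2$. Pairs with $\varepsilon\le w(S,S')\le\log(1/\varepsilon)$ contribute $o(1)$, by (11).

The remaining pairs contribute $2\sum_Af(A)b(A)$. Here $b(A)$ is the probability that $G[A]$ has exactly two components and the weight between them exceeds $\log(1/\varepsilon)$. Sets with $b(A)\le3\varepsilon$ contribute at most $6\varepsilon Z$. We show that every set with $b(A)>3\varepsilon$ lies in $\mathcal A_{\varepsilon^2}$.

Each bipartition of $A$ contributes at most $\varepsilon$ to $b(A)$. So the contributing bipartitions can be divided into two disjoint families, each contributing at least $\varepsilon$. For each family, the event that one of its bipartitions is crossed by no edge is decreasing and has probability at least $\varepsilon$. By Harris's inequality, both events occur with probability at least $\varepsilon^2$. When they do, $G[A]$ has two different empty cuts, and hence at least three components.

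Also, the union of two independent copies of $G[A]$ is connected with probability at least $3\varepsilon(1-\varepsilon)\ge2\varepsilon$. This union crosses a bipartition of weight $x$ with probability at most $2x$. So every bipartition of $A$ has weight at least $\varepsilon$. Thus $A\in\mathcal A_{\varepsilon^2}$.

By (12), we conclude that $\mathbb ED(D-1)\le e^\varepsilon\mu^2+6\varepsilon Z+o(1)$. Let $\varepsilon\to0$. ∎

**Proposition 11.** *For every $\varepsilon>0$ there is $\delta>0$ such that every rooted network with $h\le\delta$ satisfies*
$$\mathbb ED(D-1)\le(1+2\varepsilon)\mu^2+\varepsilon.$$

*Proof.* Let $n_0$ be large in terms of $\varepsilon$. Put
$$H=n_0^{-1/10},\qquad\Theta=n_0^{1/4},\qquad\eta_n=B\log(en)/n.$$
We apply Lemma 9 to $U=\mathbb ED(D-1)$ and
$$\Psi=A_n\mu^2+\varepsilon+\Theta Y,\qquad Y=\Big(\sum_{x\in V}(h_x-H)_+^4\Big)^{1/2},$$
where
$$A_{n_0}=1+\varepsilon,\qquad A_n=A_{n-1}\big(1+8\Theta\sqrt n\,\eta_n^2\big).$$
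We have $\sum_{n>n_0}\Theta\sqrt n\,\eta_n^2=O(n_0^{-1/4}\log^2n_0)$. So we may assume that $A_n\le1+2\varepsilon$ and $\eta_n\le1/4$ for all $n\ge n_0$.

*Condition 1.* Theorem 4(a) gives $U\le\mu^2+C_2\mu$ for an absolute constant $C_2$. Put $M=C_2/\varepsilon$, and consider a network with $n_0$ vertices.

* If $\mu\ge M$, then $U\le(1+\varepsilon)\mu^2$.
* If $\mu\le M$ and $h>2H$, then $\Theta Y\ge n_0^{1/20}\ge C_2M$ for large $n_0$.
* If $\mu\le M$ and $h\le2H$, then $U\le\mu^2+\varepsilon$ for large $n_0$. This holds uniformly over such networks, since Proposition 10 applies to every sequence.

In each case $U\le\Psi$.

*Condition 2.* If $w\equiv0$, then $U=\mu(\mu-1)\le\Psi$.

*Condition 3.* The function $N(\xi)=\|\xi_+\|_4^2$ on $\mathbb R^V$ is continuously differentiable, and its gradient vanishes where $N=0$. Where $N>0$, its second derivative in direction $z$ is at most
$$\frac6{N(\xi)}\sum_x(\xi_x)_+^2z_x^2\le6\|z\|_4^2.$$
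Therefore
$$N(\xi+z)\le N(\xi)+\nabla N(\xi)\cdot z+3\|z\|_4^2.$$

Let $uv$ be quiet. Take $\xi_x=h_x-H$, and let $z_x$ be the change in $h_x$ when the edge $uv$ is forced to be present. Then $|z_x|\le q_{uv}$, and $z_x=\partial_{uv}h_x$ by (7). Identifying $u$ and $v$ removes a repeated coordinate from $\xi+z$, so
$$Y(w/uv)\le N(\xi+z)\le Y+\partial_{uv}Y+3\sqrt n\,q_{uv}^2.$$
Write $q_{uv}=\eta\mu$, where $\eta\le\eta_n$. Condition 3 now reduces to
$$A_{n-1}(1-\eta)^2+3\Theta\sqrt n\,\eta^2\le A_n(1-2\eta).$$
This holds because
$$(A_n-A_{n-1})(1-2\eta)\ge4A_{n-1}\Theta\sqrt n\,\eta_n^2\ge(A_{n-1}+3\Theta\sqrt n)\,\eta^2.$$

Thus $U\le\Psi$ for $n\ge n_0$. If $h\le H$, then $Y=0$, which gives the claimed bound. For $n<n_0$, we have $U\le n_0^2\,\mathbb P(D\ge1)\le n_0^3h$. So $\delta=\min(H,\varepsilon/n_0^3)$ works. ∎

**Proof of Theorem 2.** Passing to subsequences, we may assume that either $Z\to\infty$ or $Z$ is bounded. In the first case, Theorem 1 gives $\mathbb P(G\text{ is connected})\to0$, as required.

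In the second case $\mu$ is bounded, and Proposition 11 gives
$$\operatorname{Var}D-\mu=\mathbb ED(D-1)-\mu^2\le o(1).$$
Order the vertices with $o$ first. For $v\ne o$, let $I_v$ indicate that $v$ is connected to no earlier vertex. Then $D=\sum_vI_v$ and $\mathbb EI_v\le h$. Each $I_v$ is an increasing function of the independent indicators of missing edges.

For a sum $D$, with mean $\mu$, of indicators that are increasing functions of independent variables, the Stein–Chen bound [2, Chapter 2] states that
$$d_{\rm TV}\big(D,\mathrm{Poisson}(\mu)\big)\le\frac{1-e^{-\mu}}{\mu}\Big(\operatorname{Var}D-\mu+2\sum_v(\mathbb EI_v)^2\Big).$$
The right side tends to zero, since $\sum_v(\mathbb EI_v)^2\le h\mu$.

By Theorem 4(c), $2^D$ is uniformly integrable. Hence $1+Z=\mathbb E2^D=e^\mu+o(1)$, so $\mu=\log(1+Z)+o(1)$. This proves the Poisson approximation. In particular, $\mathbb P(D=0)=1/(1+Z)+o(1)$. ∎
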